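\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rb}{\bar r}
\newcommand{\zb}{\bar z}
\newcommand{\ob}{\bar\omega}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}

\title{Global regularity for colliding vortex rings in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that smooth, axisymmetric, swirl-free initial data in the geometry of colliding vortex rings give rise to a global classical solution of the incompressible Euler equation, with bounded energy, in every dimension $d\geq 3$. This is the geometry in which a shock-type singularity has been proposed in high dimension, and global regularity was previously known only for $d\leq 6$. For vorticity of arbitrary sign we prove that, in every dimension, the solution stays smooth at every point of space up to and including the end of its Sobolev lifespan, and continues as a global weak solution with locally bounded vorticity. The Sobolev norms can therefore break down only at spatial infinity. The main new estimate is an almost monotonicity formula, valid at very small scales, which shows that fluid carried far from the axis by colliding rings cannot come back.
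\end{abstract}

\section{Introduction}

An ideal incompressible fluid in $\R^d$, with velocity $u$ and pressure $p$, is governed by the Euler equation
\begin{equation}\label{Euler}
\partial_t u+(u\cdot\nabla)u+\nabla p=0,\qquad \nabla\cdot u=0 .
\end{equation}
Its regularity is controlled by the vorticity matrix $A_{ij}=\frac12(\partial_iu_j-\partial_ju_i)$, which for $d\geq3$ is both transported and stretched by the flow.

The simplest flows with vortex stretching are the axisymmetric, swirl-free ones. Write $x=(x',z)\in\R^{d-1}\times\R$, $r=|x'|$ and $e_r=(x'/r,0)$. These are the flows of the form
\[
u=u_r(r,z,t)e_r+u_z(r,z,t)e_z .
\]
Their vorticity is described by the scalar $\omega=\partial_ru_z-\partial_zu_r$, which satisfies
\begin{equation}\label{Transport}
(\partial_t+u\cdot\nabla)\frac{\omega}{r^{d-2}}=0 .
\end{equation}
For $d=3$, this conservation law gives global regularity, as was shown by Ukhovskii and Yudovich \cite{UY}. In higher dimension it is much less effective, for two reasons. The transported quantity is in general unbounded near the axis, even for Schwartz data, and the factor $r^{d-2}$ grows rapidly away from the axis.

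Drivas and Elgindi \cite{DE} asked whether smooth solutions in this class can form singularities when $d$ is large. Miller \cite{MillerInf} found that a formal limit $d\to\infty$ develops a shock of Burgers type. The candidate put forward for finite $d$ \cite{MT,GMT,Miller} is a pair of \emph{colliding vortex rings}:
\begin{equation}\label{Colliding}
\omega^0(r,-z)=-\omega^0(r,z),\qquad \omega^0(r,z)\geq0\quad\text{for } z>0 .
\end{equation}
We will show that such data never force a singularity, whatever the dimension. We consider data $u^0\in H^\infty_{df}(\R^d)$ with
\begin{equation}\label{Decay}
|\omega^0|\leq \frac{C_0\, r}{(1+|x|)^{d+4}} ,
\end{equation}
a condition satisfied by all axisymmetric, swirl-free Schwartz fields. We write $T_{max}\in(0,\infty]$ for the lifespan of the solution in Sobolev spaces.

\begin{theorem}\label{MainThm}
Let $d\geq3$, and suppose that $u^0\in H^\infty_{df}(\R^d)$ is axisymmetric, swirl-free, and satisfies \eqref{Colliding} and \eqref{Decay}. Then the Euler equation has a global, axisymmetric, swirl-free, classical solution
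\[
u\in C^1\big([0,\infty);C^\infty(\R^d)\big),\qquad p\in C\big([0,\infty);C^\infty(\R^d)\big),
\]
with initial data $u^0$. It agrees with the Sobolev solution on $[0,T_{max})$, and for all $t\geq0$,
\begin{equation}\label{MainBounds}
\|u(\cdot,t)\|_{L^2}\leq\|u^0\|_{L^2},\qquad
|\omega(r,z,t)|\leq Ce^{Ct}\big(r+r^{d-2}\big),
\end{equation}
where $C$ depends only on $d$ and $C_0$.
\end{theorem}

Without any sign or parity condition, we show that the first singularity can never occur at a point of $\R^d$.

\begin{theorem}\label{GeneralThm}
Let $d\geq3$, and suppose that $u^0\in H^\infty_{df}(\R^d)$ is axisymmetric, swirl-free, and satisfies \eqref{Decay}. Then the Euler equation has a global, continuous, axisymmetric, swirl-free weak solution with initial data $u^0$, which satisfies \eqref{MainBounds} and agrees with the Sobolev solution on $[0,T_{max})$. This solution is classical on a relatively open set $\cO\subset\R^d\times[0,\infty)$ such that
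\begin{enumerate}
\item[(a)] $\cO$ contains every point $(x,t)$ with $t\leq T_{max}$, including $t=T_{max}$ if $T_{max}<\infty$;
\item[(b)] for every $t\geq0$, $\cO$ contains $(x,t)$ for all $x$ on the axis, and for almost every $x\in\R^d$.
\end{enumerate}
\end{theorem}

\begin{remark}
Global regularity for $d=4$ was proven by Choi, Jeong and Lim \cite{CJL} and by Miller and Tsai \cite{MT} when $\omega^0/r^{2}$ is bounded. Lim and Jeong \cite{LJ} reached $d\leq6$ for compactly supported vorticity with $\omega^0/r^{d-2}$ bounded. The boundedness assumption was removed by Miller \cite{Miller} for $d=4$, and by Shao, Wei and Zhang \cite{SWZ} for $d\leq6$. For $d\geq7$, the results we know of either confine the fluid to a cylinder \cite{SWZ}, or require the vorticity to have a single sign \cite{Lim}. In the first case the wall keeps the vorticity from running away to $r=\infty$, and in the second the conserved impulse does. Colliding rings have no such protection, and are in fact known to spread without bound \cite{CJ,GMT}.
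\end{remark}

\begin{remark}\label{ScopeRemark}
We do not prove that $T_{max}=\infty$ when $d\geq7$, and there is good reason to doubt it. The estimates of \cite{LJ} allow the radius of the support to grow according to $\dot R\sim R^{(d-2)/4}$. For $d=3$, del Pino, Juneman, Musso and Wei \cite{PJMW} have constructed colliding vortex patches that attain this rate. For $d\geq7$ the same law would carry a ring to infinity in finite time. Theorem \ref{GeneralThm} shows that the Sobolev norms can break down only at infinity. For instance, if $\omega^0$ has compact support and $T_{max}<\infty$, then by \eqref{MainBounds} and the Beale--Kato--Majda criterion the support cannot stay in any cylinder. Theorem \ref{MainThm} shows that, for colliding rings, the flow left behind remains smooth forever.

After $T_{max}$ we claim neither uniqueness nor equality in the energy bound. We also claim only one derivative in time, since the pressure feels the energy located arbitrarily far away.
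\end{remark}

\begin{remark}
The proof has two parts. The first is a bound on vortex stretching in a neighbourhood of the axis, which gives the vorticity bound in \eqref{MainBounds}. Working in a shrinking neighbourhood of the axis is an idea of Shao, Wei and Zhang \cite{SWZ}, and the way we treat distant vorticity is in the spirit of Danchin \cite{Danchin} and Miller \cite{Miller}. It follows that the solution is smooth at every point whose backward trajectory does not come from infinity.

The second part, which is the main novelty, rules out trajectories that come from infinity. This cannot be done by a bound on the speed, because the available bounds are superlinear in $r$, and because fluid does move inward on top of an outgoing ring. We use instead the positive measure
\[
\diff\nu_t=r^{d-1}z\,\omega\diff r\diff z\qquad\text{on }\{z>0\},
\]
whose total mass grows at most linearly in time (compare \cite[Theorem 1.6]{MT}). We prove that, up to a bounded error, $\nu_t$ flows only outward. At radius $R$ this remains true when $\nu_t$ is observed at scales as small as $R^{-(d-1)}$, provided its density there is bounded. A particle travelling inward can therefore meet each portion of $\nu_t$ only once. An induction on scales then finds a stretch of its path along which there is too little vorticity to move it.

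Symmetrization of the Biot--Savart kernel was used for one-sided confinement in the half plane in \cite{ISG,ILL}, and to obtain monotone global moments of colliding rings in \cite{CJ,GMT}. The confinement results concern the edge of the support, whereas we need to control every particle inside it. Our localized formula is analogous to the monotonicity formulas for the Korteweg--de Vries equation of Kato \cite{Kato} and of Martel and Merle \cite{MM}.
\end{remark}

\subsection{Definitions}

We let $H^s_{df}(\R^d)$ be the space of divergence-free vector fields in $H^s$, and set $H^\infty_{df}=\bigcap_sH^s_{df}$. Convergence in $C^\infty(\R^d)$ means locally uniform convergence of all derivatives.

\begin{definition}
A weak solution with initial data $u^0$ is a weakly continuous map $u:[0,\infty)\to L^2_{df}(\R^d)$ such that, for all $t\geq0$ and all divergence-free $\varphi\in C_c^\infty(\R^d;\R^d)$,
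\begin{equation}\label{Weak}
\int u(\cdot,t)\cdot\varphi\diff x-\int u^0\cdot\varphi\diff x=\int_0^t\!\!\int u\otimes u:\nabla\varphi\diff x\diff t' .
\end{equation}
It is classical on a relatively open set $\cO$ if there is a pressure $p$ such that $u$, $\partial_tu$, $p$ and all of their spatial derivatives are continuous on $\cO$, and \eqref{Euler} holds there.
\end{definition}

We use the following standard theorem \cite{BKM,KP}.

\begin{theorem}\label{LWP}
For every $u^0\in H^\infty_{df}(\R^d)$ there is a unique maximal solution $u\in C^1([0,T_{max});H^\infty_{df})$ of \eqref{Euler}, and it conserves the $L^2$ norm. If $T_{max}<\infty$, then $\int_0^{T_{max}}\|A(\cdot,t)\|_{L^\infty}\diff t=\infty$.
\end{theorem}

We call this the Sobolev solution. By uniqueness it inherits the symmetries of its data. Throughout the paper,
\[
m=d-2,\qquad \diff\mu=r^m\diff r\diff z,\qquad \Omega=\frac{\omega}{r^m},\qquad q=\frac{\omega}{r}.
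\]
The flow preserves $\mu$, which is Lebesgue measure up to a constant factor. For two points $(r,z)$ and $(\rb,\zb)$ of the half plane $\Pi=\{r>0\}$, we put
\[
\eta=r-\rb,\qquad D=\eta^2+(z-\zb)^2,\qquad s=\frac{D}{r\rb},\qquad S^2=r\rb+D=r\rb(1+s).
\]
Note that $S^2\approx r^2+\rb^2+(z-\zb)^2$. A bar over a function means that it is evaluated at $(\rb,\zb)$. Constants implicit in $\lesssim$ and $\approx$ depend only on $d$.

\section{Bound on vortex stretching}

In this section we construct global approximate solutions, and prove the bounds \eqref{MainBounds} for them. No sign condition is used.

If $u$ is smooth, then $q$ is smooth and even in $r$. We may therefore view it as a smooth axisymmetric function of $y=(y',z)\in\R^{d+1}\times\R=\R^{d+2}$, with $r=|y'|$. This lifting is well known for $d=3$; see \cite{HouLi}. We begin by recording the Biot--Savart law in this form.

\begin{proposition}\label{BSProp}
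Let $q\in L^1\cap L^\infty(\R^{d+2})$ be smooth and axisymmetric, and let $f=(-\Delta_{\R^{d+2}})^{-1}q$ and $\psi=r^{m+1}f$. The unique $u\in L^2_{df}(\R^d)$ with vorticity $\omega=rq$ is
\begin{equation}\label{uf}
u_r=r\partial_zf=r^{-m}\partial_z\psi,\qquad u_z=-(m+1)f-r\partial_rf=-r^{-m}\partial_r\psi ,
\end{equation}
and
\begin{equation}\label{Isometry}
\int_\Pi|u|^2\diff\mu=\int_\Pi|\nabla f|^2r^{m+2}\diff r\diff z=\int_\Pi\psi\,\omega\diff r\diff z .
\end{equation}
Moreover, $\psi=\int_\Pi G\,\ob\diff\rb\diff\zb$, where
\[
G=(r\rb)^{m/2}F(s),\qquad F(s)=\frac1{2\pi}\int_0^\pi\frac{\sin^{m+1}\theta}{(s+2-2\cos\theta)^{(m+2)/2}}\diff\theta .
\]
\end{proposition}

\begin{proof}
The field \eqref{uf} is divergence free, and its vorticity is $-r\Delta f$. If $f$ is any axisymmetric function in $C_c^\infty(\R^{d+2})$, then
\[
r^m|u|^2=r^{-m}|\nabla\psi|^2=r^{m+2}|\nabla f|^2+(m+1)\partial_r(r^{m+1}f^2).
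\]
By density, \eqref{uf} is therefore a multiple of an isometry from the axisymmetric functions in $\dot H^1(\R^{d+2})$ into $L^2_{df}(\R^d)$. Since $q\in L^1\cap L^\infty\subset\dot H^{-1}$, this gives \eqref{Isometry}. Uniqueness holds because a field in $L^2$ with no divergence and no vorticity is zero. The formula for $G$ is the Newtonian potential in $\R^{m+4}$, written in cylindrical coordinates.
\end{proof}

\begin{proposition}\label{FProp}
For all $\sigma>0$ and $k=1,2$,
\begin{equation}\label{FBound}
(-1)^kF^{(k)}(\sigma)\approx\sigma^{-k}(1+\sigma)^{-\frac{m+2}2}.
\end{equation}
Furthermore, for all $0<\epsilon\leq1$,
\begin{equation}\label{FBound2}
|(\sigma F')'|\lesssim|F'|,\qquad |(\sigma F')'|\lesssim\epsilon|F'|+\epsilon^{-1}(1+\sigma)^{-\frac{m+4}2}.
\end{equation}
\end{proposition}

\begin{proof}
Differentiate under the integral sign. For $\sigma\leq1$, the result is comparable to
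\[
\int_0^{\pi/2}\theta^{m+1}(\sigma+\theta^2)^{-\frac{m+2}2-k}\diff\theta\approx\sigma^{-k},
\]
and for $\sigma\geq1$ it is comparable to $\sigma^{-\frac{m+2}2-k}$. This proves \eqref{FBound}, and with it the first bound in \eqref{FBound2}. In the same way, $F(\sigma)\lesssim1+\log(1/\sigma)$ for $\sigma\leq1$.

Off the diagonal, $G$ is annihilated by $\partial_r^2-\frac mr\partial_r+\partial_z^2$. Since $r^2|\nabla s|^2=s(s+4)$ and $r^2(\partial_r^2+\partial_z^2)s=2(s+2)$, this says that
\[
4(\sigma F')'=\tfrac{m(m+2)}4F-\sigma^2F''-2\sigma F' .
\]
For $\sigma\leq1$ we obtain $|(\sigma F')'|\lesssim\sigma^{-1/2}\leq\epsilon\sigma^{-1}+\epsilon^{-1}$. For $\sigma\geq1$ we have $|(\sigma F')'|\lesssim|F'|\approx\sigma^{-\frac{m+4}2}$. This proves the second bound.
\end{proof}

From now on, fix an exponent $p_*$ with
\[
p_*>\frac{m+2}{m}\qquad\text{and}\qquad (m-1)p_*<m+1 .
\]
This is possible because $(m+2)(m-1)<m(m+1)$. The second inequality and \eqref{Decay} imply that $\Omega^0\in L^1(\mu)\cap L^{p_*}(\mu)$.

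\begin{proposition}\label{VeloProp}
In the setting of Proposition \ref{BSProp},
\[
|u_r(r,z)|\lesssim r\big(\|\Omega\|_{L^1(\mu)}+\|\Omega\|_{L^{p_*}(\mu)}\big)+\int_{D\leq r^2/4}\frac{|\ob|}{\sqrt D}\diff\rb\diff\zb .
\]
\end{proposition}

\begin{proof}
By \eqref{FBound}, the kernel of $u_r$ satisfies
\begin{equation}\label{KernelBound}
r^{-m}|\partial_zG|\lesssim\frac{r\,\rb^{m+1}}{S^{m+2}\sqrt D}\lesssim\frac1{\sqrt D}.
\end{equation}
We use the last bound when $D\leq r^2/4$. When $D>r^2/4$ we have $D\approx S^2$, so the kernel is $\lesssim rS^{-2}$. This region contributes at most a multiple of
\[
r\int_\Pi\frac{|\bar\Omega|}{\rb^2+(z-\zb)^2}\diff\mu(\rb,\zb).
\]
The weight is bounded outside the unit half disc centred at $(0,z)$. On that half disc it belongs to $L^{p_*'}(\mu)$, because $2p_*'<m+2$. H\"older's inequality completes the proof.
\end{proof}

Our approximation removes vorticity that travels too far. We need to do so without changing signs or increasing the energy, and a convex cutoff has this property. Let $\chi(\rho)=\exp(-2\rho/(1-\rho))$ for $0\leq\rho<1$, and $\chi(\rho)=0$ for $\rho\geq1$. This function is smooth, convex and nonincreasing. Let $\kappa$ be the even number in $\{m,m+1\}$, and for $n\geq1$ set
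\[
\chi_n(r)=\chi(r^\kappa/n^\kappa).
\]
Then $\chi_n$ is smooth on $\R^d$ and on $\R^{d+2}$, it vanishes for $r\geq n$, and
\begin{equation}\label{ChiClose}
0\leq1-\chi_n(r)\leq2r^\kappa n^{-m}.
\end{equation}

\begin{lemma}\label{CutLemma}
In the setting of Proposition \ref{BSProp}, let $\tilde u$ be the velocity with vorticity $\chi_n\omega$. Then $\|\tilde u\|_{L^2}\leq\|u\|_{L^2}$. If $u\in H^\infty_{df}$, then $\tilde u\in H^\infty_{df}$.
\end{lemma}

\begin{proof}
The function $-r^{-m}\chi_n'=\kappa n^{-\kappa}r^{\kappa-1-m}|\chi'(r^\kappa/n^\kappa)|$ is nonincreasing, so $(r^{-m}\chi_n')'\geq0$. Let $g\in C_c^\infty(\R^{d+2})$ be axisymmetric, and let $\phi=r^{m+1}g$. Integrating by parts,
\[
\int_\Pi r^{-m}|\nabla(\chi_n\phi)|^2=\int_\Pi r^{-m}\chi_n^2|\nabla\phi|^2-\int_\Pi\chi_n(r^{-m}\chi_n')'\phi^2\leq\int_\Pi r^{-m}|\nabla\phi|^2 .
\]
By the proof of Proposition \ref{BSProp}, this means that $\|\chi_ng\|_{\dot H^1}\leq\|g\|_{\dot H^1}$. By duality, $\|\chi_nq\|_{\dot H^{-1}}\leq\|q\|_{\dot H^{-1}}$, and \eqref{Isometry} gives the first claim. The second follows because the vorticity matrix of $\tilde u$ is $\chi_nA\in H^\infty$.
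\end{proof}

\begin{definition}
Let $u^0$ be as in Theorem \ref{GeneralThm}, and let $t_j=jn^{\frac12-m}$ for $j\geq0$. The truncated solution $u^{(n)}$ is obtained from $u^0$ by multiplying the vorticity by $\chi_n$ at each time $t_j$, starting with $t_0=0$, and following the Sobolev solution between these times. It is taken to be right continuous, and it is defined until one of these Sobolev solutions ceases to exist.
\end{definition}

On a compact interval of existence, $u^{(n)}$ is bounded and Lipschitz in space. By \eqref{Transport}, along a trajectory $X(t)$ with radius $r(t)$,
\begin{equation}\label{Lagrange}
\Omega(X(t),t)=\Omega^0(X(0))\prod_{t_j\leq t}\chi_n(r(t_j)).
\end{equation}
Hence on such an interval $\omega$ has bounded support in $r$, and is $O\big(r(1+|z|)^{-d-4}\big)$. In particular, Proposition \ref{BSProp} applies. The norms $\|\Omega\|_{L^1(\mu)}$, $\|\Omega\|_{L^{p_*}(\mu)}$ and $\|u^{(n)}\|_{L^2}$ never exceed their initial values, and \eqref{Colliding} is preserved if it holds initially.

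\begin{theorem}\label{StretchThm}
There is a constant $C=C(d,C_0)$ with the following property. Let $T>0$ and $\Lambda=Ce^{CT}$. For all sufficiently large $n$, the truncated solution exists on $[0,T]$, and on this interval
\begin{equation}\label{VortBound}
|\omega(r,z,t)|\leq\Lambda(r+r^m).
\end{equation}
\end{theorem}

\begin{proof}
We first work on the part of $[0,T]$ where the solution exists. For $0<\varepsilon\leq1$ to be chosen, let
\[
b(t)=\sup_{0<r\leq\varepsilon,\ z\in\R}\frac{|u_r(r,z,t)|}{r},\qquad \beta(t)=\int_0^tb(t')\diff t' .
\]
Along any trajectory, the derivative of $\log\min(r(t),\varepsilon)$ is at most $b(t)$. A particle at radius $r$ at time $t$ therefore started at a radius $r_0\geq\min(r,\varepsilon)e^{-\beta(t)}$. Since $|\Omega^0|\leq C_0r^{1-m}$, we obtain from \eqref{Lagrange} that
\begin{equation}\label{VortBeta}
|\omega(r,z,t)|\leq C_0e^{(m-1)\beta(t)}r^m\min(r,\varepsilon)^{1-m}.
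\end{equation}
Apply Proposition \ref{VeloProp} with $r\leq\varepsilon$. On the disc $D\leq r^2/4$ we have $|\ob|\lesssim C_0\varepsilon e^{(m-1)\beta(t)}$, and the integral of $D^{-1/2}$ over this disc is $\pi r$. Therefore
\[
b(t)\leq L+L\varepsilon e^{(m-1)\beta(t)},
\]
for a constant $L\geq1$ depending only on $d$ and $C_0$. Choose $\varepsilon=e^{-3(m-1)LT}$. As long as $\beta(t)\leq3LT$ we have $b(t)\leq2L$, and so $\beta(t)\leq2LT$ by continuity. Now \eqref{VortBound} follows from \eqref{VortBeta}.

Next apply Proposition \ref{VeloProp} with $r\geq1$, splitting the last integral at $D=1/4$. Using \eqref{VortBound} and $\int_\Pi|\omega|=\|\Omega\|_{L^1(\mu)}$, we find that $|u_r|\leq C_Tr^m$ for $r\geq1$, with $C_T$ independent of $n$. A particle thus needs a time of at least $2^{-m}C_T^{-1}n^{1-m}$ to move from radius $n$ to radius $2n$. For large $n$, this exceeds $t_{j+1}-t_j$. The vorticity then stays supported in $\{r\leq2n\}$, so it is bounded by \eqref{VortBound}. Theorem \ref{LWP} shows that the solution exists on all of $[0,T]$.
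\end{proof}

\begin{remark}
As an a priori estimate, \eqref{VortBound} does not need the vorticity to vanish linearly at the axis. If the factor $r$ in \eqref{Decay} is replaced by $r^\alpha$, the same argument gives $|\omega|\leq Ce^{Ct}(r^\alpha+r^m)$, provided that there is an exponent $p_*>(m+2)/m$ with $(m-\alpha)p_*<m+1$. This happens exactly when $\alpha>1-2/d$. Below this exponent, singularities are known to form; see Elgindi \cite{Elgindi} and Shao, Wei, Zhang and Zhang \cite{SWZZ}.
\end{remark}

\section{Bound on inward transport}

In this section we show that fluid cannot return from large distances. We assume \eqref{Colliding}, fix $T>0$, and let $u$ be a truncated solution on $[0,T]$ as in Theorem \ref{StretchThm}. All bounds will be independent of $n$.

By symmetry we may work in the quadrant $Q=\{r>0,\ z>0\}$, where $\omega\geq0$. Put
\[
D_*=\eta^2+(z+\zb)^2=D+4z\zb,\qquad s_*=\frac{D_*}{r\rb}.
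\]
Then $\psi=\int_Q\cG\,\ob\diff\rb\diff\zb$, where
\[
\cG=(r\rb)^{m/2}\big(F(s)-F(s_*)\big)=(r\rb)^{m/2}\int_s^{s_*}|F'(\sigma)|\diff\sigma .
\]
We write $\iint$ for integration over $Q\times Q$. By \eqref{Isometry},
\begin{equation}\label{Energy}
\iint\cG\,\omega\ob=\int_Q|u|^2\diff\mu\leq E:=\int_Q|u^0|^2\diff\mu .
\end{equation}
Let $\diff\nu_t=r^{m+1}z\,\omega\diff r\diff z$ on $Q$. For a set $V$ of radii, $\nu_t(V)$ denotes the measure of $\{r\in V\}$. Finally, let
\[
H=2(r\rb)^{\frac m2-1}\int_s^{s_*}F''\diff\sigma\geq0,\qquad
J=2(r\rb)^{\frac m2}\int_s^{s_*}(\sigma F')'\diff\sigma,\qquad
\Theta=(r\rb)^{m+1}z\zb .
\]
Note that $\Theta\,\omega\ob$ is the density of $\nu_t\otimes\nu_t$.

\begin{lemma}\label{KernelLemma}
We have the identities
\begin{align}
z\partial_z\cG+\zb\partial_{\zb}\cG&=\eta^2H-J,&
z\partial_z\cG-\zb\partial_{\zb}\cG&=-(z^2-\zb^2)H,\label{IdZ}\\
r\partial_r\cG&=\tfrac12(m\cG+J)-r\eta H,&
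\rb\partial_{\rb}\cG&=\tfrac12(m\cG+J)+\rb\eta H.\label{IdR}
\end{align}
For all $0<\epsilon\leq1$, we have the bounds
\begin{align}
\eta^2H+|J|&\lesssim\cG,\label{BoundA}\\
(z^2-\zb^2)^2H\leq DD_*H&\lesssim\Theta S^{-m-2},\label{BoundB}\\
|J|&\lesssim\epsilon\,\cG+\epsilon^{-1}\Theta S^{-m-4}.\label{BoundC}
\end{align}
\end{lemma}

\begin{proof}
We have $H=2(r\rb)^{\frac m2-1}(F'(s_*)-F'(s))$ and $J=2(r\rb)^{\frac m2}(s_*F'(s_*)-sF'(s))$. Differentiating $\cG$ gives
\begin{equation}\label{dzG}
\partial_z\cG=2(r\rb)^{\frac m2-1}\big((z-\zb)F'(s)-(z+\zb)F'(s_*)\big),
\end{equation}
and the same formula with $z$ and $\zb$ exchanged. Since $(z-\zb)^2=D-\eta^2$ and $(z+\zb)^2=D_*-\eta^2$, this proves \eqref{IdZ}. The identities \eqref{IdR} follow from $r\partial_rs=2\eta/\rb-s$, $r\partial_rs_*=2\eta/\rb-s_*$, and symmetry.

For $s\leq\sigma\leq s_*$ we have $\eta^2/(r\rb)\leq\sigma$, and $\sigma F''+|(\sigma F')'|\lesssim|F'|$ by Proposition \ref{FProp}. This gives \eqref{BoundA}. Next, by \eqref{FBound},
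\[
H\lesssim(r\rb)^{\frac m2-1}(1+s)^{-\frac{m+2}2}\Big(\frac1s-\frac1{s_*}\Big)=\frac{4\Theta}{S^{m+2}DD_*},
\]
which gives \eqref{BoundB}. Finally, \eqref{BoundC} follows from \eqref{FBound2} and $s_*-s=4z\zb/(r\rb)$.
\end{proof}

\begin{proposition}\label{IdentityProp}
Let $a(r)$ be smooth and constant outside a compact subset of $(0,\infty)$, and let $w=ra'$. Between truncation times,
\[
\frac{\diff}{\diff t}\int a\diff\nu_t=\frac12\iint(K_0+K_1+K_2+K_3)\,\omega\ob,
\]
where
\begin{align*}
K_0&=\tfrac12(a+\bar a)\big((m+2)(\eta^2H-J)-m\cG\big),\\
K_1&=\tfrac12(w+\bar w)\eta^2H-\tfrac12(w-\bar w)(z^2-\zb^2)H,\\
K_2&=\tfrac12(r+\rb)(a-\bar a)\eta H-\tfrac{m+1}2(a-\bar a)(z^2-\zb^2)H,\\
K_3&=-\tfrac12(w+\bar w)J .
\end{align*}
In particular, $|\frac{\diff}{\diff t}\nu_t(Q)|\lesssim E$ between truncation times, and there is a constant $I$, depending only on $u^0$ and $T$, such that $\nu_t(Q)\leq I$ on $[0,T]$.
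\end{proposition}

\begin{proof}
Equation \eqref{Transport} is equivalent to $\partial_t\omega+\partial_r(u_r\omega)+\partial_z(u_z\omega)=0$. We test it against $r^{m+1}z\,a(r)$, which vanishes on $\partial Q$. The integrals converge absolutely, because $\omega$ has bounded support in $r$ and is $O(r(1+z)^{-d-4})$. Let $h=(m+1)a+w$. By \eqref{uf},
\[
\frac{\diff}{\diff t}\int a\diff\nu_t=\int_Q\big(h\,z\partial_z\psi-a\,r\partial_r\psi\big)\omega
=\iint\big(h\,z\partial_z\cG-a\,r\partial_r\cG\big)\omega\ob .
\]
Symmetrize in the two points. By \eqref{IdZ} and \eqref{IdR}, twice the symmetrized kernel is
\[
\frac{h+\bar h}2(\eta^2H-J)-\frac{h-\bar h}2(z^2-\zb^2)H-\frac{a+\bar a}2(m\cG+J)+(ar-\bar a\rb)\eta H .
\]
Substituting $ar-\bar a\rb=\frac12(a+\bar a)\eta+\frac12(r+\rb)(a-\bar a)$ gives the identity.

When $a=1$ only $K_0$ remains, and $|K_0|\lesssim\cG$ by \eqref{BoundA}. The last claim now follows from \eqref{Energy}, because $\nu_0(Q)$ is finite by \eqref{Decay} and truncation decreases $\nu_t$.
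\end{proof}

Fix $\theta\in C_c^\infty(-1,1)$ with $\int\theta^2=1$, and define the smoothed step function
\[
a_{c,\delta}(r)=\int_{-\infty}^{(r-c)/\delta}\theta(\rho)^2\diff\rho .
\]
It equals $0$ for $r\leq c-\delta$, and $1$ for $r\geq c+\delta$. We say that $\nu_t$ has \emph{density at most $B$ at $c$ down to scale $\delta$} if
\begin{equation}\label{Density}
\nu_t([c-\rho,c+\rho])\leq B\rho\qquad\text{for all }\rho\geq\delta .
\end{equation}
A dyadic decomposition shows that \eqref{Density} implies
\begin{equation}\label{Poisson}
\int\frac{\diff\nu_t(\rb,\zb)}{\delta^2+(c-\rb)^2}\lesssim\frac B\delta .
\end{equation}

The next proposition is the almost monotonicity formula. A direct estimate of the left side of \eqref{Monotone} by the energy would lose negative powers of $\delta$. The point is that these terms have a good sign, up to errors that carry the factor $R^{-m-1}$.

\begin{proposition}\label{MonotoneProp}
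Let $R\geq1$, $c\in[2R,3R]$ and $R^{-m-1}\leq\delta\leq1$. Suppose that $t$ is not a truncation time, and that \eqref{Density} holds at time $t$. Then
\begin{equation}\label{Monotone}
\frac{\diff}{\diff t}\int(1-a_{c,\delta})\diff\nu_t\lesssim E+(B+I)^2 .
\end{equation}
\end{proposition}

\begin{proof}
Since $|\frac{\diff}{\diff t}\nu_t(Q)|\lesssim E$, it suffices to bound the four terms of Proposition \ref{IdentityProp} from below, with $a=a_{c,\delta}$. Let $V=[c-\delta,c+\delta]\subset[R,4R]$. The kernels $K_1,K_2,K_3$ vanish unless $\max(r,\rb)\geq R$, so in estimating them we may assume that $S\gtrsim R$.

\emph{The term $K_0$.} By \eqref{BoundA} and \eqref{Energy}, $\iint|K_0|\omega\ob\lesssim E$.

\emph{The term $K_1$.} We have $w=\vartheta^2$, where $\vartheta(r)=(r/\delta)^{1/2}\theta((r-c)/\delta)$. This function is supported in $V$, and $|\vartheta|+\delta|\vartheta'|\lesssim(R/\delta)^{1/2}$. Therefore
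\[
\frac{(\vartheta-\bar\vartheta)^2}{\eta^2}\lesssim\frac R\delta\,\frac{\mathbf 1_V(r)+\mathbf 1_V(\rb)}{\delta^2+\eta^2}.
\]
We also have $(w-\bar w)^2\leq2(w+\bar w)(\vartheta-\bar\vartheta)^2$. Young's inequality lets us absorb the second part of $K_1$ into the first, and \eqref{BoundB} gives
\[
-K_1\leq\frac{(\vartheta-\bar\vartheta)^2}{4\eta^2}(z^2-\zb^2)^2H
\lesssim\frac{1}{R^{m+1}\delta}\,\frac{\mathbf 1_V(r)+\mathbf 1_V(\rb)}{\delta^2+\eta^2}\,\Theta .
\]
If $r\in V$, then $\delta^2+\eta^2\approx\delta^2+(c-\rb)^2$. By \eqref{Density} and \eqref{Poisson},
\[
-\iint K_1\,\omega\ob\lesssim\frac1{R^{m+1}\delta}\cdot B\delta\cdot\frac B\delta=\frac{B^2}{R^{m+1}\delta}.
\]

\emph{The term $K_2$.} Since $a$ is nondecreasing, $(a-\bar a)\eta=|a-\bar a||\eta|$. We apply Young's inequality again, and then use $|a-\bar a|\lesssim|\eta|/\delta$ and \eqref{BoundB}:
\[
-K_2\lesssim\frac{|a-\bar a|}{(r+\rb)|\eta|}(z^2-\zb^2)^2H\lesssim\frac{\Theta}{R^{m+3}\delta},
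\qquad\text{so}\qquad
-\iint K_2\,\omega\ob\lesssim\frac{I^2}{R^{m+3}\delta}.
\]

\emph{The term $K_3$.} We have $w\lesssim(R/\delta)\mathbf 1_V$. Taking $\epsilon=\delta/R$ in \eqref{BoundC},
\[
|K_3|\lesssim\cG+\frac{\mathbf 1_V(r)+\mathbf 1_V(\rb)}{R^{m+2}\delta^2}\,\Theta,
\qquad\text{so}\qquad
\iint|K_3|\,\omega\ob\lesssim E+\frac{BI}{R^{m+2}\delta}.
\]
Since $R^{m+1}\delta\geq1$, adding the four bounds proves \eqref{Monotone}.
\end{proof}

We next show that the fluid is slow wherever $\nu_t$ has bounded density at small scales.

\begin{proposition}\label{SlowProp}
Let $R\geq1$ and $c\in[2R,3R]$. If \eqref{Density} holds at time $t$ with $\delta=R^{-m}$, then
\[
|u_r(c,z,t)|\lesssim\Lambda+B\qquad\text{for all }z\in\R .
\]
\end{proposition}

\begin{proof}
We may assume that $z\geq0$, and we take $r=c$. Applying \eqref{KernelBound} to $(\rb,\zb)$ and to its reflection gives $r^{-m}|\partial_z\cG|\lesssim D^{-1/2}$. By \eqref{VortBound}, the region $D\leq\delta^2$ contributes $\lesssim\delta\Lambda R^m=\Lambda$ to $u_r$.

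For the remaining region, write \eqref{dzG} as
\[
\partial_z\cG=-(z-\zb)H-4(r\rb)^{\frac m2-1}\zb F'(s_*).
\]
We use \eqref{BoundB}, \eqref{FBound}, the inequality $|z-\zb|z\leq D_*$, and $S\gtrsim r$, to obtain
\[
r^{-m}|\partial_z\cG|\lesssim\frac{r\,\rb^{m+1}\zb}{S^{m+2}D}\lesssim\frac{\rb^{m+1}\zb}{R^{m+1}D}.
\]
When $D>\delta^2$ we have $2D\geq\delta^2+\eta^2$. By \eqref{Poisson}, this region contributes $\lesssim R^{-m-1}B/\delta\leq B$.
\end{proof}

\begin{theorem}\label{NoReturnThm}
There is a number $R_0$, depending only on $u^0$ and $T$, with the following property. If $R\geq R_0$ is an integer, then no particle trajectory of $u$ has radius at least $3R$ at one time in $[0,T]$ and radius at most $2R$ at a later time in $[0,T]$.
\end{theorem}

\begin{proof}
Suppose that there is such a trajectory, with radius $r(t)$, and that $R\geq8$. Let
\[
\ell_k=R^{1-k},\qquad N(c,t)=\nu_t((0,c)).
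\]
For $k=0,\dots,m$ we will construct nested intervals of radii $U_k=[c_k,c_k+\ell_k]$, nested intervals of time $\cT_k$, and constants $B_0\leq B_1\leq\dots\leq B_m$ depending only on $u^0$ and $T$, such that
\begin{enumerate}
\item[(i)] $r(t)\in U_k$ for all $t\in\cT_k$, with $r=c_k+\ell_k$ at the start of $\cT_k$ and $r=c_k$ at its end;
\item[(ii)] $|\cT_k|\leq B_kR^{-k}$;
\item[(iii)] $N(c_k+2\ell_k,t)-N(c_k-\ell_k,t')\leq B_kR^{-k}$ for all $t,t'\in\cT_k$.
\end{enumerate}
For $k=0$, take $U_0=[2R,3R]$, let $\cT_0$ be an interval during which the particle crosses $U_0$ inward, and let $B_0=T+I$.

\emph{Step 1: density.} Suppose that the construction has been carried out up to level $k$. We claim that
\begin{equation}\label{LevelDensity}
\nu_t([c-\rho,c+\rho])\leq B_k\rho\qquad\text{for all }t\in\cT_k,\ c\in U_k,\ \rho\geq\ell_{k+1}.
\end{equation}
If $\rho\geq\ell_0$, this follows from $\nu_t(Q)\leq B_0$. Otherwise, choose $i\leq k$ with $\ell_{i+1}\leq\rho\leq\ell_i$. Then $[c-\rho,c+\rho]\subset[c_i-\ell_i,c_i+2\ell_i]$. By (iii) at level $i$, with $t'=t$, the measure of this interval is at most $B_iR^{-i}=B_i\ell_{i+1}\leq B_k\rho$.

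\emph{Step 2: a monotone function.} Suppose that $k<m$, and let $\delta=\ell_{k+1}$, so that $R^{1-m}\leq\delta\leq1$. By \eqref{LevelDensity} and Proposition \ref{MonotoneProp}, there is a constant $C_k\lesssim E+(B_k+I)^2$, independent of $R$, such that
\[
M(c,t)=\int(1-a_{c,\delta})\diff\nu_t-C_kt
\]
is nonincreasing in $t\in\cT_k$ for each $c\in U_k$. Here we have also used that truncation decreases $\nu_t$. The function $M$ is nondecreasing in $c$, and
\begin{equation}\label{Sandwich}
N(c-\delta,t)\leq M(c,t)+C_kt\leq N(c+\delta,t).
\end{equation}

\emph{Step 3: passing to the next scale.} For $j=0,\dots,R$, let $y_j=c_k+\ell_k-j\delta$, and let $\tau_j$ be the first time in $\cT_k$ at which $r(t)=y_j$. The $y_j$ decrease and the $\tau_j$ increase, so the sequence $\gamma_j=M(y_j,\tau_j)$ is nonincreasing. By \eqref{Sandwich}, (ii) and (iii),
\[
\gamma_0-\gamma_R\leq N(y_0+\delta,\tau_0)-N(y_R-\delta,\tau_R)+C_k|\cT_k|\leq(1+C_k)B_kR^{-k}.
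\]
For $2\leq j\leq R-3$, let
\[
e_j=\gamma_{j-2}-\gamma_{j+3}+(1+C_k)(\tau_{j+1}-\tau_j).
\]
There are at least $R/2$ such indices, and
\[
\sum_je_j\leq5(\gamma_0-\gamma_R)+(1+C_k)|\cT_k|\leq6(1+C_k)B_kR^{-k}.
\]
Set $B_{k+1}=12(1+C_k)B_k$, and fix an index $j$ with $e_j\leq B_{k+1}R^{-k-1}$.

Let $U_{k+1}=[y_{j+1},y_j]$. Let $\cT_{k+1}$ begin at the last time before $\tau_{j+1}$ at which $r(t)=y_j$, and end at $\tau_{j+1}$. Then (i) holds. Since $\cT_{k+1}\subset[\tau_j,\tau_{j+1}]$, so does (ii). For $t,t'\in\cT_{k+1}$, \eqref{Sandwich} and the monotonicity of $M$ in time give
\begin{align*}
N(y_{j-1},t)&\leq M(y_{j-2},t)+C_kt\leq\gamma_{j-2}+C_kt,\\
N(y_{j+2},t')&\geq M(y_{j+3},t')+C_kt'\geq\gamma_{j+3}+C_kt'.
\end{align*}
Hence $N(y_{j-1},t)-N(y_{j+2},t')\leq e_j$, which is (iii) at level $k+1$.

\emph{Step 4: conclusion.} At level $k=m$, \eqref{LevelDensity} says that for every $t\in\cT_m$, the measure $\nu_t$ has density at most $B_m$ at $r(t)$ down to scale $\ell_{m+1}=R^{-m}$. By Proposition \ref{SlowProp}, $|\dot r(t)|\lesssim\Lambda+B_m$ on $\cT_m$. It follows from (i) and (ii) that
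\[
R^{1-m}=\ell_m\lesssim(\Lambda+B_m)B_mR^{-m}.
\]
Thus $R\lesssim(\Lambda+B_m)B_m$, and the right side depends only on $u^0$ and $T$.
\end{proof}

\section{Global regularity}

In this section we let $n\to\infty$, and show that the limit is smooth wherever its trajectories can be followed back to the initial time. Theorems \ref{MainThm} and \ref{GeneralThm} will then follow. Until the last proof we assume only the hypotheses of Theorem \ref{GeneralThm}.

Let $q_n$ and $f_n$ be the functions on $\R^{d+2}$ that correspond to $u^{(n)}$. To an axisymmetric function $f$ on $\R^{d+2}$ we associate the vector field
\begin{equation}\label{vDef}
v=\big(y'\partial_zf,\ -(m+1)f-y'\cdot\nabla_{y'}f\big).
\end{equation}
By \eqref{uf}, the velocity $u$ is the restriction of $v$ to a copy of $\R^d$ containing the axis. The trajectories of $u$ and of $v$ are the same in the variables $(r,z)$.

\begin{proposition}\label{LimitProp}
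Along a subsequence, $f_n\to f$ and $\nabla f_n\to\nabla f$ locally uniformly on $\R^{d+2}\times[0,\infty)$. The limits are continuous. On each set $\{r\leq L\}\times[0,T]$, the functions $f$, $\nabla f$ and $v$ are bounded, and log-Lipschitz in space uniformly in time. The corresponding velocity $u$ is a weak solution with initial data $u^0$, satisfies \eqref{MainBounds}, and agrees with the Sobolev solution on $[0,T_{max})$.
\end{proposition}

\begin{proof}
By \eqref{Isometry}, $f_n(\cdot,t)$ is bounded in $\dot H^1(\R^{d+2})$, and hence in $L^{2(d+2)/d}$. By \eqref{VortBound}, $|\Delta f_n|=|q_n|\leq\Lambda(1+r^{m-1})$ on $[0,T]$. Interior estimates for the Laplacian on unit balls show that $f_n$ and $\nabla f_n$ are bounded and log-Lipschitz on $\{r\leq L\}$, uniformly in $n$ and in $t\in[0,T]$.

Let $\varphi\in C_c^\infty(\R^d;\R^d)$ be divergence free. By the Poincar\'e lemma with compact supports, $\varphi_i=\partial_j\Phi_{ij}$ for an antisymmetric matrix $\Phi\in C_c^\infty$, and then $\int u^{(n)}\cdot\varphi=\int A^{(n)}:\Phi$. By \eqref{ChiClose} and \eqref{VortBound}, each truncation changes this integral by $O(n^{-m})$. There are at most $1+Tn^{m-\frac12}$ truncation times in $[0,T]$. Therefore $u^{(n)}$ satisfies \eqref{Weak} on $[0,T]$ with an error $O(n^{-1/2})$.

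The Arzel\`a--Ascoli argument now gives a subsequence and a weakly continuous limit $u$, such that $u^{(n)}(\cdot,t)\rightharpoonup u(\cdot,t)$ in $L^2$, uniformly on bounded time intervals. By \eqref{Isometry}, $f_n(\cdot,t)$ converges weakly in $\dot H^1$ in the same sense. The uniform local bounds upgrade this to locally uniform convergence of $f_n$ and $\nabla f_n$ to continuous limits. We can thus pass to the limit in \eqref{Weak}, in the energy bound, and in \eqref{VortBound}. Taking $T=t$ gives \eqref{MainBounds}.

By density, \eqref{Weak} holds for all $\varphi\in H^\infty_{df}$. We may therefore test against the Sobolev solution $\tilde u$. Together with the energy bound, this gives the usual weak--strong estimate
\[
\|(u-\tilde u)(\cdot,t)\|_{L^2}^2\leq2\int_0^t\|\nabla\tilde u\|_{L^\infty}\|u-\tilde u\|_{L^2}^2\diff t',\qquad t<T_{max}.
\]
Gr\"onwall's inequality shows that $u=\tilde u$ on $[0,T_{max})$.
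\end{proof}

By Osgood's theorem, through each point $(y,t)$ there passes a unique maximal backward trajectory $Y(\cdot\,;y,t)$ of $v$. Define
\[
\cO=\{(y,t):\ Y(\cdot\,;y,t)\text{ exists on all of }[0,t]\}.
\]
This set is relatively open, axisymmetric and invariant under the backward flow. We use the same letter for the corresponding subset of $\R^d\times[0,\infty)$. We will use two consequences of Proposition \ref{LimitProp}. First, since $v$ is bounded on cylinders, the radius is unbounded along the backward trajectory of any point outside $\cO$. Second, by Osgood stability, the trajectories $Y_n$ of the truncated solutions converge to $Y$ on every compact interval on which $Y$ exists, locally uniformly in $(y,t)$.

\begin{proposition}\label{RegularProp}
The solution $u$ is classical on $\cO$.
\end{proposition}

\begin{proof}
We have $q=r^{m-1}\Omega$, and $\frac{\diff}{\diff t}\log r=\partial_zf_n$ along trajectories of $u^{(n)}$. Hence \eqref{Lagrange} can be written as
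\[
q_n(y,t)=q^0(Y_n(0))\exp\Big((m-1)\int_0^t\partial_zf_n(Y_n(t'),t')\diff t'\Big)\prod_{t_j\leq t}\chi_n(Y_n(t_j)).
\]
By continuity, this formula holds on the axis as well. Locally on $\cO$ the trajectories are bounded, so the product is $1+O(n^{-1/2})$ by \eqref{ChiClose}. In the limit we obtain, on $\cO$,
\begin{equation}\label{qFormula}
-\Delta f(y,t)=q(y,t)=q^0(Y(0;y,t))\exp\Big((m-1)\int_0^t\partial_zf(Y(t';y,t),t')\diff t'\Big).
\end{equation}

Say that a function belongs to $\mathcal C^k$ if each point of $\cO$ has a neighbourhood on which the function is bounded in $C^{k,\alpha}$ in space, uniformly in time, for some $\alpha\in(0,1)$. A backward trajectory from a point of $\cO$ is a compact subset of $\cO$, so finitely many such neighbourhoods cover a tube around it.

Since $v$ is locally log-Lipschitz, $Y$ is locally H\"older continuous in $y$, and \eqref{qFormula} gives $q\in\mathcal C^0$. Suppose that $q\in\mathcal C^k$. The interior Schauder estimate gives $f\in\mathcal C^{k+2}$, so that $v$ and $\partial_zf$ belong to $\mathcal C^{k+1}$. The flow of $v$ has the same regularity, and \eqref{qFormula} gives $q\in\mathcal C^{k+1}$. By induction, all spatial derivatives of $u$ are locally bounded on $\cO$. Since $u$ is continuous, they are continuous by interpolation.

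For any $\varphi\in C_c^\infty(\R^d;\R^d)$, we may use its Leray projection as a test function in \eqref{Weak}. This shows that, in the sense of distributions,
\[
\partial_tu+\nabla\cdot(u\otimes u)+\nabla p=0,\qquad p=\partial_i\partial_j(-\Delta)^{-1}(u_iu_j).
\]
Near a point of $\cO$, split $u\otimes u$ with a smooth spatial cutoff that equals one near the point and is supported where $u$ is smooth. The inner part contributes to $p$ a function with continuous spatial derivatives of all orders. The outer part is integrated against a kernel that is smooth, and tends to zero at infinity together with its derivatives. Since $u$ is continuous everywhere and bounded in $L^2$, this contribution also has continuous spatial derivatives. The equation then gives the same regularity for $\partial_tu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GeneralThm}]
By Propositions \ref{LimitProp} and \ref{RegularProp}, it remains to prove (a) and (b).

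If $t<T_{max}$, then $u$ is bounded on $\R^d\times[0,t]$, so every point $(x,t)$ lies in $\cO$. If $t=T_{max}<\infty$, the backward trajectory from $(x,t)$ exists for a short time, after which it is at a point of $\cO$. This proves (a).

A trajectory that meets the axis stays on it, so points of the axis lie in $\cO$. Now fix $t$, and let $\lambda_n(x)$ be the length of the trajectory of $u^{(n)}$ on $[0,t]$ that ends at $x$. The flow of $u^{(n)}$ preserves volume, so $\|\lambda_n\|_{L^2}\leq t\|u^0\|_{L^2}$. If $(x,t)\notin\cO$, then $\lambda_n(x)\to\infty$. By Fatou's lemma, this can happen only on a null set, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
We must show that $\cO=\R^d\times[0,\infty)$. Suppose that $(x,T)\notin\cO$. Let $R_0$ be given by Theorem \ref{NoReturnThm}, and choose an integer $R\geq R_0$ with $2R>|x|$. The backward trajectory from $(x,T)$ has radius greater than $3R$ at some earlier time. For large $n$, the same is true of the backward trajectory of $u^{(n)}$ from $(x,T)$. That trajectory moves from radius greater than $3R$ to radius less than $2R$ within $[0,T]$, which contradicts Theorem \ref{NoReturnThm}.
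\end{proof}

\section{Hypothesis satisfied for generic data}

We finish by checking that \eqref{Decay} asks only for decay at infinity. It imposes no vanishing at the axis beyond what smoothness already forces.

\begin{proposition}
Every axisymmetric, swirl-free, divergence-free Schwartz field satisfies \eqref{Decay}. Furthermore, for every axisymmetric Schwartz function $q^0$ on $\R^{d+2}$, there is a field $u^0\in H^\infty_{df}(\R^d)$ with vorticity $\omega^0=rq^0$, and this field satisfies \eqref{Decay}.
\end{proposition}

\begin{proof}
If $u^0$ is Schwartz, then $\omega^0(r,z)=2A_{1d}(r,0,\dots,0,z)$ is a Schwartz function on $\R^2$ that is odd in $r$. Hence $\omega^0/r$ decays faster than every power, which proves the first claim.

For the second claim, Proposition \ref{BSProp} gives $u^0\in L^2_{df}$. The nonzero entries of its vorticity matrix are the Schwartz functions $\pm\frac12x_iq^0$, $i<d$. Therefore $u^0\in H^\infty_{df}$, and \eqref{Decay} is immediate.
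\end{proof}

\begin{remark}
For example, Theorem \ref{MainThm} applies in every dimension to $\omega^0=rz\,e^{-r^2-z^2}$. For this vorticity, $\omega^0/r^{d-2}$ is unbounded as soon as $d\geq4$.
\end{remark}

\end{document}
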